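\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\fo}{f_{\mathrm{o}}}
\newcommand{\foe}{f_{\mathrm{oe}}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Diag}{Diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{The sharp bound $2n/7$ for induced subgraphs\\ with prescribed degree parities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an $n$-vertex graph without isolated vertices, and let $\ell:V(G)\to\{0,1\}$. We prove that $G$ has an induced subgraph on at least $2n/7$ vertices in which every vertex $v$ has degree congruent to $\ell(v)$ modulo $2$. In particular, $G$ has an induced subgraph on at least $2n/7$ vertices with all degrees odd. The best previous bounds were $2n/11$ and $n/5$, respectively. The constant $2/7$ is optimal in both problems, and we determine both extremal functions exactly for every $n\ge2$.
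\end{abstract}

\section{Introduction}

All graphs are finite and simple. Let $G$ be a graph with vertex set $V$. For $S\subseteq V$ and $v\in V$, write $d_S(v)=|N_G(v)\cap S|$. Given a labeling $\ell:V\to\F_2$, a set $S\subseteq V$ is \emph{$\ell$-admissible} if $d_S(v)\equiv\ell(v)\pmod 2$ for every $v\in S$. Let $h_\ell(G)$ be the largest size of an $\ell$-admissible set, and put
\[
 \fo(G)=h_{\one}(G),\qquad \foe(G)=\min_\ell h_\ell(G),
\]
where $\one$ is the all-one labeling. Thus $\fo(G)$ is the largest order of an induced subgraph with all degrees odd, and $\foe(G)\le\fo(G)$. Let $c_{\mathrm o}$ and $c_{\mathrm{oe}}$ be the infima of $\fo(G)/|V|$ and $\foe(G)/|V|$ over all nonempty graphs without isolated vertices.

\subsection*{Previous results}

Caro~\cite{Caro} recorded the folklore conjecture that $c_{\mathrm o}>0$. He also observed that the complement of the $7$-cycle gives $c_{\mathrm o}\le 2/7$. After lower bounds on $\fo$ of order $\sqrt n$ by Caro~\cite{Caro} and $n/\log n$ by Scott~\cite{Scott}, Ferber and Krivelevich~\cite{FK} proved that $c_{\mathrm o}\ge10^{-4}$. Yang and Zeng improved this to $1/1088$ (see~\cite{AGGZ}). Ai, Guo, Gutin, Hao and Yeo~\cite{AGGHY1} showed that $c_{\mathrm{oe}}>0$, and Gutin, Hao and Zhou~\cite{GHZ} proved that $c_{\mathrm{oe}}>2/21$ by weighted counting. The best general bounds we know of are
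\[
 c_{\mathrm o}\ge\frac15\qquad\text{and}\qquad c_{\mathrm{oe}}\ge\frac2{11}.
\]
The first is due to Zeng~\cite{Zeng}, who remarks that his argument allows a marginal improvement. The second is due to Guo, Gutin, Hao, Shi, Zhang and Zhou~\cite{GGHSZZ}.

Better bounds were known in special classes of graphs without isolated vertices. For example, $\fo(G)\ge 65n/256$ for bipartite graphs~\cite{GGHSZZ}, and $\fo(G)\ge 2n/7$ for graphs of maximum degree at most four~\cite{AGGHY2}. Gutin, Hao and Zhou~\cite{GHZ} ask whether $c_{\mathrm o}=2/7$ (see also~\cite{AGGHY2,Zeng}), and how much smaller $c_{\mathrm{oe}}$ can be.

\subsection*{New results}

We answer both questions: $c_{\mathrm o}=c_{\mathrm{oe}}=2/7$.

\begin{theorem}\label{thm:main}
Every $n$-vertex graph $G$ without isolated vertices satisfies
\[
 \fo(G)\ \ge\ \foe(G)\ \ge\ \frac{2n}{7}.
\]
\end{theorem}

After rounding, the theorem is sharp for every order.

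\begin{corollary}\label{cor:exact}
Let $n\ge2$. Over all $n$-vertex graphs without isolated vertices, the minimum of $\foe(G)$ is $\lceil 2n/7\rceil$ and the minimum of $\fo(G)$ is $2\lceil n/7\rceil$.
\end{corollary}

Scott~\cite{Scott} conjectured that $\fo(G)\ge n/\chi(G)$ for graphs without isolated vertices. Wang and Wu disproved this for bipartite graphs, while Zeng's bound proves it when $\chi(G)\ge5$; see~\cite{GGHSZZ}. Since $2/7>1/4$, Theorem~\ref{thm:main} also proves it when $\chi(G)=4$.

\subsection*{Outline and sources of ideas}

Fix $\ell$. A set $A\subseteq V$ splits the other vertices into those with the right parity of degree into $A$ and those with the wrong parity:
\[
 R(A)=\{v\in V\setminus A: d_A(v)\equiv\ell(v)\},\qquad
 W(A)=\{v\in V\setminus A: d_A(v)\not\equiv\ell(v)\}.
\]
Let $\ell^*(v)=\ell(v)+d_V(v)\bmod 2$. After a reduction that removes twins with different labels, we find one set $A$ satisfying the three inequalities
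\begin{equation}\label{eq:three}
 2h_\ell(G)\ge |R(A)|,\qquad
 3h_\ell(G)\ge n-|W(A)|,\qquad
 |R(A)|-2|W(A)|\ge h_{\ell^*}(G).
\end{equation}
Together they give $8h_\ell(G)\ge 2n+h_{\ell^*}(G)$. If $\ell$ minimizes $h_\ell(G)$, then $7h_\ell(G)\ge2n$.

The first inequality holds for every $A$. It is due to Guo et al.~\cite[Section~3]{GGHSZZ} and builds on Zeng's odd cuts~\cite{Zeng}. Lemma~\ref{lem:solve} below is a linear-algebraic variant of the odd-cut argument and of Gallai's even partition theorem. It is related to the Schur complement lemma of Ai, Guo, Gutin and Zhou~\cite[Section~4]{AGGZ}. Lemma~\ref{lem:third} is a deterministic, abstract version of another of their results~\cite[Section~3]{AGGZ}: there is a random set inducing an even subgraph on which every nonzero linear form takes each value with probability at least $1/3$. We use the same three-way split at a vertex, whose symmetry goes back to Bouchet's isotropic systems~\cite{Bouchet}.

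The main new steps are a criterion for the second inequality (Lemma~\ref{lem:support}), an extremal choice of $A$ that meets this criterion (Lemma~\ref{lem:choice}), and the comparison with $\ell^*$ (Proposition~\ref{prop:dual}). We prove everything we use.

\section{An affine space associated with a vertex set}\label{sec:space}

Vectors and matrices are over $\F$, and degrees in equations over $\F$ are read modulo $2$. We write $\one_S$ for the indicator vector of $S$ and $|x|$ for the number of nonzero coordinates of $x$. The symbol $[\mathcal P]$ is $1$ if the statement $\mathcal P$ holds and $0$ otherwise. We need two standard facts.

\begin{lemma}\label{lem:linear}
\textup{(a)} The diagonal of a symmetric matrix over $\F$ lies in its column space.

\textup{(b)} An affine subspace of $\F^X$ of dimension $k$ contains a vector $x$ with $|x|\ge k$.
\end{lemma}

\begin{proof}
(a) Let $B$ be symmetric with diagonal $\delta$. For every $y$ we have $y^{\top}By=\delta^{\top}y$, since the off-diagonal terms cancel in pairs. Hence $\delta\in(\ker B)^\perp$, which is the column space of $B$.

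(b) A matrix whose rows form a basis of the direction space has $k$ linearly independent columns. The affine subspace projects bijectively onto these $k$ coordinates, so one of its vectors equals $1$ on all of them.
\end{proof}

Fix a graph $G$ with vertex set $V$ and adjacency matrix $M$, and fix a labeling $\ell$. For $x\in\F^V$ and $v\in V$ put
\[
 p_v(x)=(Mx)_v+\ell(v).
\]
Call $x$ \emph{admissible} if its support is $\ell$-admissible. Equivalently, there is no vertex $v$ with $x_v=p_v(x)=1$. Define three affine functions
\[
 f_{v,1}(x)=x_v,\qquad f_{v,2}(x)=p_v(x),\qquad f_{v,3}(x)=1+x_v+p_v(x).
\]
Their sum is identically $1$. If $x_v=p_v(x)=1$, then all three equal $1$.

Now fix $A\subseteq V$, write $R=R(A)$ and $W=W(A)$, and put
\[
 \varepsilon_v=d_A(v)+\ell(v)\in\F\qquad(v\in V).
\]
Thus $\varepsilon_v=0$ on $R$ and $\varepsilon_v=1$ on $W$. Define
\begin{align*}
 L&=\{x\in\F^V:\ x|_W=0,\ \ p_a(x)=\varepsilon_a(1+x_a)\text{ for all }a\in A\},\\
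 U&=\{y\in\F^V:\ y|_W=0,\ \ (My)_a=\varepsilon_a y_a\text{ for all }a\in A\}.
\end{align*}
If $x\in L$, then no vertex $v\in A\cup W$ has $x_v=p_v(x)=1$. So for a point of $L$, admissibility has to be checked only at the vertices of $R$.

\begin{lemma}\label{lem:solve}
For every map $\sigma:R\to\{1,2,3\}$ there is an $x\in L$ with $f_{v,\sigma(v)}(x)=0$ for all $v\in R$. Every such $x$ is admissible.
\end{lemma}

\begin{proof}
Let $T=A\cup\{v\in R:\sigma(v)\ne1\}$. Define $\delta\in\F^T$ by $\delta_a=\varepsilon_a$ for $a\in A$ and $\delta_v=[\sigma(v)=3]$ for $v\in T\cap R$. The required conditions say that $x$ vanishes outside $T$ and that $p_v(x)=\delta_v(1+x_v)$ for all $v\in T$. Let $M[T]$ be the principal submatrix of $M$ indexed by $T$, and put $B=M[T]+\Diag(\delta)$. We must solve
\[
 B\,(x|_T)=\ell|_T+\delta .
\]
For $a\in A$ we have $(B\one_A)_a=d_A(a)+\varepsilon_a=\ell(a)$. For $v\in T\cap R$ we have $(B\one_A)_v=d_A(v)=\ell(v)$. Hence $\ell|_T$ is in the column space of $B$. So is $\delta$, by Lemma~\ref{lem:linear}(a), and therefore a solution exists.

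At each $v\in R$, one of the three functions $f_{v,k}$ vanishes at $x$. This excludes $x_v=p_v(x)=1$, so $x$ is admissible.
\end{proof}

In particular, $L$ is a nonempty affine space, and its direction space is $U$.

\begin{lemma}[Guo et al.~\cite{GGHSZZ}]\label{lem:half}
For every $A\subseteq V$ we have $2h_\ell(G)\ge|R(A)|$.
\end{lemma}

\begin{proof}
The space $U$ is defined by $|A|+|W|$ linear equations, so $\dim U\ge|R|$. By Lemma~\ref{lem:linear}(b), there is a $y\in U$ with $|y|\ge|R|$. For each $v\in R$, the three differences $f_{v,k}(x+y)-f_{v,k}(x)$, $k=1,2,3$, do not depend on $x$ and sum to $0$ in $\F$. Hence one of them is $0$; let $\sigma(v)$ be its index.

Take $x\in L$ as in Lemma~\ref{lem:solve}. Then $x+y$ lies in $L$ and satisfies the same equations, so both $x$ and $x+y$ are admissible. Therefore $2h_\ell(G)\ge|x|+|x+y|\ge|y|\ge|R|$.
\end{proof}

\section{Keeping a third of the vertices outside $W$}

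\begin{lemma}\label{lem:third}
Let $K$ be a nonempty finite affine space over $\F$, and let $I$ be a finite set. For each $i\in I$, let $f_{i,1},f_{i,2},f_{i,3}:K\to\F$ be affine functions whose sum is identically $1$. Suppose that for every $\sigma:I\to\{1,2,3\}$ the set
\[
 K_\sigma=\{x\in K: f_{i,\sigma(i)}(x)=0\text{ for all }i\in I\}
\]
is nonempty. Let $g_1,\dots,g_m$ be nonconstant affine functions on $K$, with repetitions allowed. Then there are a map $\sigma$ and a point $x\in K_\sigma$ such that $g_j(x)=1$ for at least $m/3$ indices $j$.
\end{lemma}

\begin{proof}
We use induction on $|I|$. If $I=\emptyset$, the claim holds because each $g_j$ equals $1$ on half of $K$.

Otherwise fix $i\in I$ and write $f_k=f_{i,k}$. If some $f_k$ is identically $0$ on $K$, apply the induction hypothesis to $K$ and $I\setminus\{i\}$, and set $\sigma(i)=k$. So assume that no $f_k$ is identically $0$. Each $f_k$ has a zero by hypothesis, so all three are nonconstant. The sum of any two of them is $1$ plus the third, so it is nonconstant too. Hence the six functions $f_k$ and $1+f_k$, $k=1,2,3$, are distinct.

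Let $m_k$ be the number of occurrences of $f_k$ in the list $g_1,\dots,g_m$. By symmetry we may assume that $m_1\le m_2$ and $m_1\le m_3$. Let $c$ be the number of occurrences of $1+f_1$. Set $\sigma(i)=1$ and $K'=\{x\in K:f_1(x)=0\}$. The nonemptiness hypothesis holds for $K'$ and $I\setminus\{i\}$.

Remove from the list $m_1$ copies of each of $f_1,f_2,f_3$, and all $c$ copies of $1+f_1$. On $K'$ we have $f_1=0$ and $f_2+f_3=1$. So at every point of $K'$, exactly $m_1+c$ of the removed functions equal $1$.

The only nonconstant affine functions on $K$ that are constant on the hyperplane $K'$ are $f_1$ and $1+f_1$. Thus the remaining $m-3m_1-c$ functions are nonconstant on $K'$. Applying the induction hypothesis to them, we complete $\sigma$ and obtain a point of $K_\sigma$ at which at least
\[
 \frac{m-3m_1-c}{3}+m_1+c\ \ge\ \frac m3
\]
of the original functions equal $1$.
\end{proof}

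We return to the notation of Section~\ref{sec:space}. We want to apply Lemma~\ref{lem:third} to the coordinate functions on $L$, but some of them may be constant. Call a vertex $u\in A\cup R$ \emph{frozen} (with respect to $A$) if $x_u$ is constant on $L$.

\begin{lemma}\label{lem:frozen}
If $u\in A\cup R$ is frozen, then there is a nonempty set $J\subseteq A$ such that, in $\F$,
\begin{equation}\label{eq:J}
 d_J(v)+\varepsilon_v[v\in J]=[v=u]\qquad\text{for all }v\in A\cup R.
\end{equation}
\end{lemma}

\begin{proof}
Regard $U$ as a subspace of $\F^{A\cup R}$. It is the orthogonal complement of the rows indexed by $A$ of the symmetric matrix $B=M[A\cup R]+\Diag(\varepsilon|_{A\cup R})$. Since $u$ is frozen, $y_u=0$ for all $y\in U$. Hence $\one_{\{u\}}$ lies in $U^\perp$, which is the span of those rows. By symmetry, $B\one_J=\one_{\{u\}}$ for some $J\subseteq A$, and $J$ must be nonempty. This is~\eqref{eq:J}.
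\end{proof}

Frozen vertices in $R$ do no harm: each of them provides a free modification inside $A$, and these modifications make up for the loss.

\begin{lemma}\label{lem:support}
If no vertex of $A$ is frozen, then $3h_\ell(G)\ge|A|+|R(A)|$.
\end{lemma}

\begin{proof}
Let $F\subseteq R$ be the set of frozen vertices. Lemma~\ref{lem:solve} with $\sigma\equiv1$ gives a point of $L$ that vanishes on $R$. Hence every point of $L$ vanishes on $F$.

For $u\in F$, let $J_u\subseteq A$ be given by Lemma~\ref{lem:frozen}, and put $y^u=\one_{J_u}\in\F^V$. Equation~\eqref{eq:J} for $v\in A$ says that $y^u\in U$. For $v\in R$ it says that
\begin{equation}\label{eq:flip}
 (My^u)_v=[v=u].
\end{equation}
By~\eqref{eq:flip} the vectors $y^u$ are linearly independent, so their span $Y\subseteq U$ has dimension $|F|$. Put
\[
 C=\bigcup_{u\in F}J_u\subseteq A,\qquad Q=(A\cup R)\setminus(C\cup F).
\]
The functions $x\mapsto x_v$ with $v\in Q$ are nonconstant on $L$. By Lemma~\ref{lem:solve}, we may apply Lemma~\ref{lem:third} to them with $K=L$ and $I=R$. We obtain an admissible $x\in L$ with at least $|Q|/3$ ones in $Q$.

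We claim that $x+y$ is admissible for every $y\in Y$. It lies in $L$, so only the vertices $v\in R$ need to be checked. If $v\in F$, then $(x+y)_v=0$. If $v\in R\setminus F$, then $y_v=0$ because $y$ is supported in $A$, and $(My)_v=0$ by~\eqref{eq:flip}. So neither $x_v$ nor $p_v(x)$ changes when $y$ is added. This proves the claim.

Choose $y\in Y$ to maximize the number $t$ of ones of $x+y$ in $C$. Every vector of $Y$ is supported in $C$, so the restriction of $x+Y$ to $C$ is an affine space of dimension $|F|$. Lemma~\ref{lem:linear}(b) gives $t\ge|F|$. Also, every coordinate in $C$ is nonconstant on $x+Y$, so averaging over $Y$ gives $2t\ge|C|$. Hence $3t\ge|F|+|C|$. Since $x+y$ agrees with $x$ on $Q$,
\[
 3h_\ell(G)\ \ge\ 3|x+y|\ \ge\ |Q|+3t\ \ge\ |Q|+|F|+|C|\ =\ |A|+|R|.\qedhere
\]
\end{proof}

\section{Choosing the set $A$}

Two distinct vertices $u,v$ are \emph{twins} if $N_G(u)\setminus\{v\}=N_G(v)\setminus\{u\}$. They may or may not be adjacent. They are \emph{opposite twins} if, in addition, $\ell(u)\ne\ell(v)$.

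\begin{lemma}\label{lem:choice}
Suppose that $G$ has no isolated vertices and no opposite twins. Choose $A\subseteq V$ to maximize
\[
 s(A)=|R(A)|-2|W(A)|
\]
and, subject to this, to maximize $|R(A)|$. Then no vertex of $A$ is frozen.
\end{lemma}

\begin{proof}
Suppose that $u\in A$ is frozen. Take $J\subseteq A$ as in Lemma~\ref{lem:frozen} and put $A'=A\setminus J$. The vertices outside $A'$ are those of $R$, $J$ and $W$, where $R=R(A)$ and $W=W(A)$. For every $v\in V$ we have, in $\F$,
\begin{equation}\label{eq:change}
 d_{A'}(v)+\ell(v)=\varepsilon_v+d_J(v).
\end{equation}
For $v\in R$ we have $\varepsilon_v=0$, and $d_J(v)$ is even by~\eqref{eq:J}. For $v\in J$, the right side of~\eqref{eq:change} equals $[v=u]$ by~\eqref{eq:J}. Therefore
\[
 R\cup(J\setminus\{u\})\subseteq R(A'),\qquad\text{and}\qquad u\in W(A')\ \text{ if }u\in J.
\]
For $w\in W$ we have $\varepsilon_w=1$, so $w\in R(A')$ exactly when $d_J(w)$ is odd. Let $k$ be the number of such vertices $w$.

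If $u\notin J$, then $|R(A')|=|R|+|J|+k$ and $|W(A')|=|W|-k$. As $J$ is nonempty, this gives $s(A')>s(A)$, a contradiction. So $u\in J$, and
\[
 |R(A')|=|R|+|J|-1+k,\qquad |W(A')|=|W|+1-k.
\]
Consequently
\[
 s(A')-s(A)=|J|-3+3k .
\]
If $k\ge1$ or $|J|\ge3$, then $s(A')\ge s(A)$ and $|R(A')|>|R|$, contrary to the choice of $A$. Hence $k=0$ and $|J|\le2$.

Every vertex outside $J$ now has an even number of neighbors in $J$. For vertices of $W$ this holds because $k=0$. For vertices of $(A\cup R)\setminus J$ it follows from~\eqref{eq:J}, since $u\in J$.

If $J=\{u\}$, it follows that $u$ is isolated, a contradiction. So $J=\{u,a\}$ for some $a\ne u$, and $u$ and $a$ are twins. Equation~\eqref{eq:J} at $u$ and at $a$ gives
\[
 M_{ua}+\varepsilon_u=1,\qquad M_{ua}+\varepsilon_a=0.
\]
Thus $\varepsilon_u\ne\varepsilon_a$. Since the twins $u$ and $a$ both lie in $A$, we have $d_A(u)=d_A(a)$. Hence $\ell(u)\ne\ell(a)$, so they are opposite twins, a contradiction.
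\end{proof}

\begin{proposition}\label{prop:dual}
Let $G$ be an $n$-vertex graph without isolated vertices, and let $\ell$ be a labeling for which $G$ has no opposite twins. Put $\ell^*(v)=\ell(v)+d_V(v)\bmod2$. Then
\[
 8h_\ell(G)\ \ge\ 2n+h_{\ell^*}(G).
\]
\end{proposition}

\begin{proof}
Let $S$ be a largest $\ell^*$-admissible set. For every $v\in S$,
\[
 d_{V\setminus S}(v)\equiv d_V(v)+\ell^*(v)\equiv\ell(v)\pmod 2.
\]
So $R(V\setminus S)=S$ and $W(V\setminus S)=\emptyset$, which gives $s(V\setminus S)=h_{\ell^*}(G)$.

Now choose $A$ as in Lemma~\ref{lem:choice}. By maximality, $s(A)\ge h_{\ell^*}(G)$. Lemmas~\ref{lem:half} and~\ref{lem:support} give the other two inequalities in~\eqref{eq:three}. Therefore
\begin{align*}
 8h_\ell(G)=2h_\ell(G)+2\cdot3h_\ell(G)
 &\ge |R(A)|+2\bigl(n-|W(A)|\bigr)\\
 &=2n+s(A)\ \ge\ 2n+h_{\ell^*}(G).\qedhere
\end{align*}
\end{proof}

\section{Proof of the main theorem}

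\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove that $\foe(G)\ge2n/7$ by induction on $n$. The case $n=0$ is trivial. Let $n>0$, and choose $\ell$ with $h_\ell(G)=\foe(G)$.

Suppose first that there are no opposite twins. Proposition~\ref{prop:dual} gives
\[
 8\foe(G)\ \ge\ 2n+h_{\ell^*}(G)\ \ge\ 2n+\foe(G),
\]
so $\foe(G)\ge2n/7$.

Now suppose that $u$ and $v$ are opposite twins, and put $N=N_G(u)\setminus\{v\}=N_G(v)\setminus\{u\}$. Let $P$ be the set of isolated vertices of $G-\{u,v\}$. Since $G$ has no isolated vertices, $P\subseteq N$. The graph $H=G-(P\cup\{u,v\})$, which may be empty, has no isolated vertices. The set $P$ is independent and has no edges to $H$. For $i=0,1$, let $P_i$ be the set of vertices of $P$ with label $i$. We construct two $\ell$-admissible sets of $G$.

Let $S_0$ be a largest admissible set of $H$ for the restriction of $\ell$. Then $S_0\cup P_0$ is $\ell$-admissible in $G$.

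Let $S_1$ be a largest admissible set of $H$ for the restriction of $\ell+\one_N$. Since $\ell(u)\ne\ell(v)$, we can choose $w\in\{u,v\}$ with
\[
 \ell(w)\equiv|N\cap(S_1\cup P_1)|\pmod2.
\]
Then $S_1\cup P_1\cup\{w\}$ is $\ell$-admissible in $G$. Indeed, $w$ has the correct parity by its choice, and each vertex of $P_1$ has degree $1$. Each $z\in S_1$ has degree $d_{S_1}(z)+[z\in N]\equiv\ell(z)$.

Both $S_0$ and $S_1$ have at least $\foe(H)$ vertices. Hence $h_\ell(G)\ge\foe(H)+m$, where $m=\max\{|P_0|,|P_1|+1\}$. Moreover,
\[
 3m\ \ge\ |P_0|+2(|P_1|+1)\ \ge\ |P|+2.
\]
By the induction hypothesis,
\[
 \foe(G)=h_\ell(G)\ \ge\ \frac27\bigl(n-|P|-2\bigr)+\frac13\bigl(|P|+2\bigr)\ \ge\ \frac{2n}7.\qedhere
\]
\end{proof}

\section{Sharpness for every order}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
The lower bounds follow from Theorem~\ref{thm:main}, because $\foe(G)$ is an integer and $\fo(G)$ is an even integer.

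For the upper bounds, we first verify Caro's example $\Gamma=\overline{C_7}$. This graph is $4$-regular. Deleting a vertex leaves its two non-neighbors with degree $4$, so no induced subgraph on six vertices has all degrees odd. Suppose that four vertices induce a subgraph of $\Gamma$ with all degrees odd. Then they induce a subgraph of $C_7$ with all degrees even. That subgraph is a forest, so it has no edges. This is impossible, as $C_7$ has independence number $3$. Hence $\fo(\Gamma)=2$.

Note that $h_\ell$ is additive over disjoint unions. Since $\Gamma$ is connected, it has a connected induced subgraph of each order $2,\dots,7$, and each of these has $\fo=2$. Every $n\ge2$ is a sum of $\lceil n/7\rceil$ integers from $\{2,\dots,7\}$. The corresponding disjoint union has no isolated vertices and has $\fo=2\lceil n/7\rceil$.

For $\foe$, label $K_2$ by $(0,1)$, label $K_3$ by $(0,0,1)$, and label $\Gamma$ by $\one$. The values of $h_\ell$ are $1$, $1$ and $2$, respectively. Write $n=7q+r$ with $q\ge0$ and $2\le r\le8$. Take the disjoint union of $q$ copies of $\Gamma$ and the labeled graph $G_r$ in the following table.
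\[
\begin{array}{c|ccccccc}
 r&2&3&4&5&6&7&8\\ \hline
 G_r&K_2&K_3&2K_2&K_2\cup K_3&2K_3&\Gamma&K_2\cup2K_3\\
 h_\ell(G_r)&1&1&2&2&2&2&3
\end{array}
\]
In each case $h_\ell(G_r)=\lceil2r/7\rceil$. So the union has $\foe\le 2q+\lceil 2r/7\rceil=\lceil2n/7\rceil$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGGHY1}
J.~Ai, Q.~Guo, G.~Gutin, Y.~Hao and A.~Yeo,
Large induced subgraphs with prescribed degree parity,
arXiv:2509.01428.

\bibitem{AGGHY2}
J.~Ai, Q.~Guo, G.~Gutin, Y.~Hao and A.~Yeo,
Odd induced subgraphs in graphs of maximum degree four,
arXiv:2511.15489.

\bibitem{AGGZ}
J.~Ai, Q.~Guo, G.~Gutin and Y.~Zhou,
Every graph contains an odd induced subgraph with linearly many edges,
arXiv:2611.39564.

\bibitem{Bouchet}
A.~Bouchet,
Isotropic systems,
\emph{European J. Combin.} 8 (1987), 231--244.

\bibitem{Caro}
Y.~Caro,
On induced subgraphs with odd degrees,
\emph{Discrete Math.} 132 (1994), 23--28.

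\bibitem{FK}
A.~Ferber and M.~Krivelevich,
Every graph contains a linearly sized induced subgraph with all degrees odd,
\emph{Adv. Math.} 406 (2022), 108534.

\bibitem{GGHSZZ}
Q.~Guo, G.~Gutin, Y.~Hao, Y.~Shi, Y.~Zhang and Y.~Zhou,
Bounds on odd and odd-even induced subgraphs,
arXiv:2608.02339.

\bibitem{GHZ}
G.~Gutin, Y.~Hao and Y.~Zhou,
Weighted counting formula and $2n/21$ lower bound for induced subgraphs with prescribed degree parities,
arXiv:2607.16424.

\bibitem{Scott}
A.~D.~Scott,
Large induced subgraphs with all degrees odd,
\emph{Combin. Probab. Comput.} 1 (1992), 335--349.

\bibitem{Zeng}
Q.~Zeng,
Large odd induced subgraphs via odd cuts,
arXiv:2607.23266.

\end{thebibliography}

\end{document}
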